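\documentclass[a4paper,10pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\costs}{costs}
\DeclareMathOperator{\slack}{slack}
\DeclareMathOperator{\dem}{dem}
\DeclareMathOperator{\poly}{poly}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{An Approximation Scheme for Active-Time Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study energy-efficient deadline scheduling on $m$ parallel processors which are powered up and down together.
Each of $n$ preemptive jobs has a release time, a deadline, and a processing volume.
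The system pays one unit of energy for every time slot in which it is on, and $q \geq 0$ units for every wake-up.
The case $q = 0$ is the \emph{active time problem}.
It is NP-hard, and its best known approximation factor has been $2$ since 2014.
We give a deterministic polynomial-time $(1+\varepsilon)$-approximation for every fixed $\varepsilon > 0$.
It allows arbitrary execution intervals and volumes, treats $m$ and $q$ as part of the input, and uses no resource augmentation.
The analysis rests on a convexity theorem: if several schedules of a time interval all complete the jobs lying inside it, then a single schedule achieves their average progress on all jobs at almost their average costs.
\end{abstract}

\section{Introduction}
Switching off unused hardware is one of the basic ways to save energy.
In a parallel system, much of this hardware is shared.
The memory behind a multi-core chip, for example, can sleep only while every core is idle.
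A scheduler which wants to save this energy has to run its jobs at the same times, as far as their deadlines and the number of cores permit.

We model such a system by $m$ processors with one common power state.
While the system is \emph{on}, it works on up to $m$ different jobs per time slot and consumes energy at rate one.
While it is \emph{off}, it does no work and consumes nothing.
Each wake-up costs $q$.
The task is to complete every job between its release time and its deadline with as little energy as possible.

\paragraph{Previous work}
For $m = 1$, this is the power-down problem of \citet{irani}, who gave a greedy $2$-approximation.
\citet{baptiste} solved it exactly in polynomial time.
There are two natural ways to pass to $m$ processors.

In the first, every processor has its own power state.
\citet{agkk} and \citet{skeletons} obtained the factors $3+\varepsilon$ and $2+\varepsilon$ by Linear Programming.
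\citet{pltr}, whose paper is the starting point of ours, showed that a greedy algorithm spends at most $2\OPT + P$, where $P$ is the total processing volume.
The problem was recently proved NP-hard \citep{hardness}.

In the second, the power state is shared.
\citet{cgk} introduced this model for $q = 0$ as the \emph{active time problem} and solved it exactly for unit jobs and for $m = 2$.
For general instances, \citet{ckm} showed in 2014 that every inclusion-minimal feasible set of slots is a $3$-approximation and that the natural Linear Program can be rounded with a loss of $2$, which equals its integrality gap.
\citet{kk} reached the factor $2$ with a greedy algorithm.
\citet{cw} reached it with a different rounding and proposed a stronger relaxation, whose gap is at least $5/3$.
\citet{sp} proved the problem NP-hard.
\citet{nested} obtained the factor $9/5$ for laminar execution intervals and showed that this case is NP-hard as well.
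To our knowledge, no factor below $2$ was known for general instances and no approximation scheme was known even for laminar ones; see \citet{albers} for a recent account.

\paragraph{Contribution}
We settle the approximability of the active time problem, and we do so in the presence of arbitrary wake-up costs.

\begin{theorem}\label{thm:main}
For every fixed $\varepsilon > 0$, there is a deterministic polynomial-time algorithm which computes a schedule of costs at most $(1+\varepsilon)\OPT$ for $m$ processors with a shared power state.
Both $m$ and $q$ are part of the input, and all numbers may be encoded in binary.
In particular, the active time problem has a polynomial-time approximation scheme.
\end{theorem}

The hard instances of \citet{sp} have a time horizon of polynomial length, so there is no fully polynomial scheme unless $\mathrm{P} = \mathrm{NP}$.
The exponent of our running time is $2^{\poly(1/\varepsilon)}$, and we have not tried to optimize it.

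The algorithm, given in Section~\ref{sec:algorithm}, is short.
It cuts the time horizon into blocks and solves a Linear Program which picks a distribution over on-off patterns for each block.
Jobs inside a block must be completed by every pattern, whereas all other jobs only have to be completed on average.
Sampling one pattern per block would therefore leave jobs unfinished.
Instead, the algorithm searches each block for the cheapest single pattern which gives every job its average volume.

The work lies in showing that a cheap pattern of this kind exists (Theorem~\ref{thm:convex}).
It has to combine the given patterns, but changing from one pattern to another at some time harms all jobs whose execution intervals contain that time.
These intervals come in all lengths, and they may contain no unused slot in which the harm could be repaired.
We therefore let the distribution change \emph{gradually across scales}.
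We subdivide the block recursively, and each subinterval inherits the distribution of its parent with a small bias towards one pattern.
After a constant number of levels, most of the distributions are nearly concentrated on one pattern.
A job loses volume only at the single level at which its execution interval is first cut, and it loses only a small fraction, for which it holds a reserve.
At all later levels we preserve its volume exactly, using a constant number of linear equations.
Section~\ref{sec:structure} provides the tools, Section~\ref{sec:analysis} carries out this process, and Section~\ref{sec:time} bounds the running time.

Several ingredients have precedents.
Configuration programs over blocks of time were used for throughput maximization by \citet{cor}.
A martingale which takes small steps across scales and still ends in an extreme state underlies the smooth singular measures of \citet{kahane}.
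Our update rule resembles the resampling model of \citet{moran} and the stochastic localization of \citet{eldan}.
We derandomize it with the argument behind the Shapley--Folkman lemma \citep{starr}.

\paragraph{Formal Problem Statement}
An instance consists of an integer $m \geq 1$, a rational $q \geq 0$, and a set $J$ of $n$ jobs.
Job $j$ has an integer volume $p_j \geq 1$ and an \emph{execution interval} $E_j = [r_j, d_j] \subseteq \mathbb{R}$ with integer endpoints.
The earliest release time is $0$ and the last deadline is $d$.
The release times and deadlines cut $[0,d]$ into fewer than $2n$ \emph{elementary intervals}.

A \emph{slot} is an interval $[t,t+1]$ with $t \in \mathbb{Z}$.
An \emph{on-set} $A$ is a finite union of slots.
We write $|A|$ for its length and call its maximal intervals its \emph{components}.
It is \emph{feasible} if every job $j$ can be assigned to $p_j$ distinct slots of $A \cap E_j$ such that no slot receives more than $m$ jobs.
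Its costs are
\[
  \costs(A) \coloneqq |A| + q \cdot (\text{number of components of } A).
\]
We assume that a feasible on-set exists and denote the minimum costs of one by $\OPT$.

\paragraph{Costs of time sets}
The analysis cuts time at arbitrary real points.
A \emph{time set} is a finite union of bounded intervals.
We identify time sets, and likewise step functions, which differ in only finitely many points.
The costs of a time set are those of the smallest on-set containing it.
Let $\kappa \coloneqq q + 2$.
An interval adds at most one component and two partially covered slots, so for time sets $A, A'$ and an interval $X$ we have
\begin{equation}\label{eq:costs}
  \costs(A \cup A') \leq \costs(A) + \costs(A')
  \qquad\text{and}\qquad
  \costs(A \cup X) \leq \costs(A) + |X \setminus A| + \kappa .
\end{equation}

\paragraph{Fractional schedules}
A \emph{profile} is a nonnegative step function $y$ with finitely many steps and bounded support.
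We write $y(Q) \coloneqq \int_Q y$ and identify a time set $A$ with the profile $\one_A$.
A \emph{schedule in $y$} is a family $x = (x_j)_{j \in J}$ of step functions with
\[
  0 \leq x_j \leq y \cdot \one_{E_j} \qquad\text{and}\qquad \sum_{j \in J} x_j \leq m \cdot y .
\]
The profile $y$ \emph{serves} a vector $v \in \mathbb{R}_{\geq 0}^J$ if some schedule in $y$ has $\int x_j \geq v_j$ for all $j$.
A nonnegative combination of schedules is a schedule in the same combination of their profiles.
For $J' \subseteq J$, let $v(J') \coloneqq \sum_{j \in J'} v_j$ and $n_{J'} \coloneqq \sum_{j \in J'} \one_{E_j}$.
We use the following form of the usual flow criterion \citep{horn,nested}, which is proved in the appendix.

\begin{lemma}\label{lem:flow}
Let $v \in \mathbb{R}_{\geq 0}^J$.
\begin{enumerate}
\item Suppose each element $i$ of a finite set has a measure $\lambda_i \geq 0$, a capacity $\ell_i \geq 0$, and a set $J_i \subseteq J$ of eligible jobs.
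There are rates $z_{ij} \in [0,1]$, zero for $j \notin J_i$, with $\sum_j z_{ij} \leq \ell_i$ for all $i$ and $\sum_i \lambda_i z_{ij} \geq v_j$ for all $j$ if and only if $v(J') \leq \sum_i \lambda_i \min\{\ell_i, |J_i \cap J'|\}$ for all $J' \subseteq J$.
\item A profile $y$ serves $v$ if and only if $v(J') \leq \int y \min\{m, n_{J'}\}$ for all $J' \subseteq J$.
\item An on-set is feasible if and only if it serves $p = (p_j)_{j \in J}$.
\end{enumerate}
\end{lemma}
In the first two parts it clearly suffices to test sets $J'$ of jobs with $v_j > 0$.

\paragraph{Inner and boundary jobs}
Let $X$ be a closed interval.
A job $j$ is an \emph{inner job} of $X$ if $E_j$ lies in the interior of $X$.
It is a \emph{left job} if $\min X \in E_j$, and a \emph{right job} if $\max X \in E_j$ and $\min X \notin E_j$.
Left and right jobs together are the \emph{boundary jobs}.
The execution intervals of all remaining jobs are disjoint from $X$.
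A \emph{prefix} of $X$ is a subinterval containing $\min X$, and a \emph{suffix} is one containing $\max X$.

\section{Algorithm}\label{sec:algorithm}
We assume $\varepsilon \leq 1/2$ and set $\eta \coloneqq 1/\lceil 100/\varepsilon \rceil$.
The analysis uses the constants
\begin{equation}\label{eq:constants}
  \delta \coloneqq \frac{\eta^3}{4}, \qquad
  D \coloneqq \frac{1}{\eta\delta^2}, \qquad
  k \coloneqq \frac{D}{\eta}, \qquad
  B \coloneqq 2D(2k^2+2), \qquad
  C \coloneqq (k+4)(2B+1)^D .
\end{equation}
The algorithm only needs $N \coloneqq 8C/\eta$ and $K \coloneqq 3/\eta^2$.
All these constants depend on $\varepsilon$ alone, and $D, k, B, C, N, K$ are integers.

We first cut the horizon into \emph{segments}.
Let $t_0 \coloneqq 0$.
As long as some job has $r_j > t_i$, let
\[
  t_{i+1} \coloneqq \max\bigl\{\, t_i + \lfloor q \rfloor + 1,\ \min\{d_j \mid r_j > t_i\} \bigr\}.
\]
This stops at some $t_s$, and we set $t_{s+1} \coloneqq \max\{d, t_s + 1\}$.
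The segments are the intervals $[t_i, t_{i+1}]$ for $0 \leq i \leq s$.
By construction, every segment has length $\lfloor q \rfloor + 1$ or has no inner job.
Each of the first $s$ segments contains an execution interval, so $s \leq n$.
We group the segments from left to right into \emph{blocks} of $N$ segments, where the last block may have fewer.
The next lemma, also proved in the appendix, says that we can afford additive costs of $\kappa C$ per block.

\begin{lemma}\label{lem:blocks}
If the number $b$ of blocks is at least $2$, then $b \kappa C \leq \eta \OPT$.
\end{lemma}

\begin{definition}
Let $\sigma \coloneqq \lfloor \eta q \rfloor + 1$.
A \emph{configuration} of a block $I$ is an on-set $A \subseteq I$ with at most $NK$ components, each endpoint of which is a multiple of $\sigma$ or an endpoint of $I$.
\end{definition}

Our Linear Program has a variable $\mu_{I,A} \geq 0$ and a vector of variables $v^{I,A} \in \mathbb{R}_{\geq 0}^J$ for every block $I$ and every configuration $A$ of $I$.
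\begin{equation}\label{eq:lp}
\begin{aligned}
  \text{minimize}\quad & \textstyle\sum_{I,A} \mu_{I,A} \costs(A) \\
  \text{subject to}\quad
  & \textstyle\sum_{A} \mu_{I,A} = 1 && \text{for every block } I,\\
  & \mu_{I,A} \one_A \text{ serves } v^{I,A} && \text{for all } I, A,\\
  & v^{I,A}_j = \mu_{I,A}\, p_j && \text{for all } I, A \text{ and all inner jobs } j \text{ of } I,\\
  & \textstyle\sum_{I,A} v^{I,A}_j = p_j && \text{for all } j \in J.
\end{aligned}
\end{equation}
To write the second constraint linearly, we introduce for every job $j$ and every elementary interval $Y \subseteq E_j$ a variable for the volume of $j$ in $A \cap Y$.
It lies between $0$ and $\mu_{I,A}|A \cap Y|$, the variables of $Y$ sum to at most $m \mu_{I,A} |A \cap Y|$, and those of $j$ sum to $v^{I,A}_j$.

\begin{algorithm}
\caption{Block Averaging}\label{alg:main}
\begin{algorithmic}
  \State compute the blocks and their configurations
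  \State compute an optimal solution of the Linear Program~\eqref{eq:lp}
  \For{every block $I$}
    \State $v^I \gets \sum_A v^{I,A}$
    \State $A_I \gets$ a cheapest configuration of $I$ which serves $v^I$
  \EndFor
  \State \Return $\bigcup_I A_I$
\end{algorithmic}
\end{algorithm}

Note that Algorithm~\ref{alg:main} chooses $A_I$ among all configurations, including those with $\mu_{I,A} = 0$.

\begin{theorem}\label{thm:feasible}
Algorithm~\ref{alg:main} returns a feasible on-set.
\end{theorem}
\begin{proof}
Every block $I$ is a configuration of itself, so any feasible schedule gives a solution of~\eqref{eq:lp}.
The profile $\sum_A \mu_{I,A} \one_A \leq \one_I$ serves $v^I$.
Hence the configuration $I$ serves $v^I$, and $A_I$ exists.
The union of the sets $A_I$ serves $\sum_I v^I = p$ and is feasible by Lemma~\ref{lem:flow}.
\end{proof}

\section{Structure of Fractional Schedules}\label{sec:structure}

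\subsection{Moving Boundary Jobs}
For the boundary jobs of an interval, only the prefix and suffix integrals of a profile matter.

\begin{lemma}\label{lem:dominate}
Let the profiles $y, y'$ vanish outside an interval $X$, and let $y'(Y) \geq y(Y)$ for every prefix and every suffix $Y$ of $X$.
If $y$ serves $v$ and $v_j = 0$ for all inner jobs $j$ of $X$, then $y'$ serves $v$.
\end{lemma}
\begin{proof}
Only boundary jobs can have $v_j > 0$, so let $J'$ be a set of boundary jobs.
On $X$ we have $n_{J'} = f + g$, where $f$ counts the left jobs and is nonincreasing, and $g$ counts the right jobs and is nondecreasing.
In the identity
\[
  \min\{m, f+g\} = \min\{m, g\} + \min\bigl\{f, \max\{m-g, 0\}\bigr\},
\]
both summands are nonnegative, the first is nondecreasing, and the second is nonincreasing.
On $X$, the function $\min\{m, n_{J'}\}$ is therefore a nonnegative combination of indicator functions of suffixes and prefixes.
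This gives $\int y' \min\{m, n_{J'}\} \geq \int y \min\{m, n_{J'}\} \geq v(J')$, and Lemma~\ref{lem:flow} applies.
\end{proof}

We use this to round a profile in which a single time set $A_0$ can take care of all inner jobs.
The loss is small if $A_0$ is short or has a weight $\alpha$ close to $1$.

\begin{lemma}\label{lem:compact}
Let $X$ be an interval, $A_0 \subseteq X$ a time set, $\alpha \in [0,1]$, and $y_1$ a profile vanishing outside $X$ such that $y \coloneqq \alpha \one_{A_0} + y_1 \leq 1$.
Let $x^0$ be a schedule in $A_0$ and $x^1$ a schedule in $y_1$.
Suppose that $v_j \leq \int (\alpha x^0_j + x^1_j)$ for all jobs and $v_j \leq \int x^0_j$ for all inner jobs of $X$.
Then for every integer $r \geq 1$, we can add at most $r+2$ subintervals of $X$ to $A_0$ such that the resulting time set $A$ serves $v$ and
\[
  |A| \leq (1 + 2/r)\, y(X) + 3(1-\alpha)|A_0| .
\]
\end{lemma}
\begin{proof}
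Let $\hat y \coloneqq \one_{A_0} + y_1$ and $e \coloneqq (1-\alpha)|A_0|$.
Then $\hat y(X) = y(X) + e$, and $y \leq 1$ implies $y_1(A_0) \leq e$.
Choose a closed subinterval $X' \subseteq X$, possibly a single point, which maximizes $|X'| - \hat y(X')$.
Neither shrinking nor extending $X'$ increases this quantity, so
\begin{equation}\label{eq:trim}
  |Y| \geq \hat y(Y) \ \text{ for every prefix and suffix $Y$ of $X'$,}
  \qquad\text{and}\qquad
  |X \setminus X'| \leq \hat y(X \setminus X').
\end{equation}

Divide $X'$ into intervals $X_1, \ldots, X_r$ for which $y_1(X_i \setminus A_0)$ has a common value $g \leq y(X)/r$.
Since $y_1 \leq 1$, each $X_i$ has a subinterval with exactly $g$ units of time outside $A_0$.
Let $A'$ be the union of $A_0 \cap X'$ and these $r$ subintervals.
Then $|A'| \leq \hat y(X')$, and every prefix or suffix $Y$ of $X'$ satisfies
\[
  |A' \cap Y| \geq |A_0 \cap Y| + y_1(Y \setminus A_0) - g \geq \hat y(Y) - e - g .
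\]
We obtain $A''$ by adding to $A'$ the shortest prefix and the shortest suffix of $X'$ which each contain $e+g$ units of time outside $A'$.
If $|X' \setminus A'| < e+g$, we take $X'$ for both.
A prefix $Y$ of $X'$ either lies within the added prefix, or it contains the added prefix and has gained at least $e+g$.
In both cases $|A'' \cap Y| \geq \hat y(Y)$, in the first one by~\eqref{eq:trim}.
The same holds for suffixes.
Subtracting $|A_0 \cap Y|$ gives $|(A'' \setminus A_0) \cap Y| \geq y_1(Y)$.
By Lemma~\ref{lem:dominate}, there is a schedule in $A'' \setminus A_0$ which gives every boundary job $j$ of $X'$ the volume $\int_{X'} x^1_j$.

Let $A \coloneqq A'' \cup (X \setminus X')$.
We use the schedule just found on $A'' \setminus A_0$, the schedule $x^0$ on $A_0 \cap X'$, and $\alpha x^0 + x^1$ on $X \setminus X'$.
An inner job of $X'$ is an inner job of $X$ and receives $\int x^0_j$.
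Every other job receives at least $\int (\alpha x^0_j + x^1_j)$.
So $A$ serves $v$.
The two parts of $X \setminus X'$ merge with the added prefix and suffix, so we have added at most $r+2$ intervals to $A_0$.
Finally, \eqref{eq:trim} gives $|A| \leq \hat y(X) + 2(e+g) \leq (1+2/r)\, y(X) + 3e$.
\end{proof}

As a first application, we show that little is lost by considering only configurations.

\begin{lemma}\label{lem:config}
Let $I$ be a block and let the time set $A \subseteq I$ serve $v$.
Then some configuration of $I$ serves $v$ and has costs at most $(1+3\eta)\costs(A)$.
\end{lemma}
\begin{proof}
We may assume that $A$ is an on-set, and we fix a schedule in it for $v$.
In every segment $X$ of length $\lfloor q \rfloor + 1$, we fill the gaps between the components of $A \cap X$.
Each gap has length at most $q$ and filling it saves a wake-up, so the costs do not grow.
We call the result $A$ again.

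Now let $X$ be a segment for which $A \cap X$ has more than $K$ components.
Then $X$ has no inner job and $|A \cap X| > 3/\eta^2$.
Apply Lemma~\ref{lem:compact} with $A_0 = \emptyset$, $y_1 = \one_{A \cap X}$ and $r = 1/\eta$ to the volumes scheduled in $X$, and round the result outwards to slots.
This replaces $A \cap X$ by at most $1/\eta + 2$ intervals of total length at most
\[
  (1+2\eta)|A \cap X| + 2/\eta + 4 \leq (1+3\eta)|A \cap X| .
\]
The number of components of $A$ does not grow, since at least $K-1 \geq 1/\eta+2$ of them disappear and none is split.
After doing this for all such segments, at most $NK$ components remain.
We extend each of them on both sides to the nearest multiple of $\sigma$ or endpoint of $I$.
This adds a length of at most $2(\sigma-1) \leq 2\eta q$ per component.
In total, the costs have grown by at most $3\eta$ times the length of $A$ plus $2\eta$ times its wake-up costs.
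\end{proof}

\subsection{Reserves for Inner Jobs}
\begin{definition}
A job $j$ is \emph{loose} for an on-set $A$ if $|E_j \setminus A| \geq \eta |E_j|$.
\end{definition}

The next lemma gives all loose jobs some additional volume at once, using only time in which $A$ is off.
A similar scan in two directions, and covers of bounded overlap, appear in the work of \citet{hardness} on online scheduling.

\begin{lemma}\label{lem:reserve}
Let $I$ be a block and let the on-set $A \subseteq I$ serve $v$.
There is an on-set $G \subseteq I \setminus A$ with $|G| \leq 2|A|$ and a schedule in $\eta \one_G$ which gives a volume of at least $\eta^2 v_j / 2$ to every inner job $j$ of $I$ that is loose for $A$.
\end{lemma}
\begin{proof}
Scan the slots of $I$ from left to right with a counter starting at $0$.
At a slot of $A$, increase the counter by one.
At any other slot, if the counter is positive, decrease it by one and mark the slot.
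Perform a second, independent scan from right to left.
Let $G$ consist of the slots marked in at least one scan.
Then $|G| \leq 2|A|$.

We claim that $|E_j \cap G| \geq \eta |E_j \cap A|$ for every loose inner job $j$.
If $E_j \setminus A \subseteq G$, this follows from looseness.
Otherwise, both counters are $0$ when they reach some slot of $E_j \setminus A$.
The part of $E_j$ to the left of this slot then has at least as many slots marked by the first scan as it has slots of $A$.
The same holds for the part to the right and the second scan, so $|E_j \cap G| \geq |E_j \cap A|$.

Let $J'$ be a set of loose inner jobs, and let $J'' \subseteq J'$ be inclusion-minimal with $n_{J''} \geq \min\{m, n_{J'}\}$.
Then $n_{J''} \leq 2m$.
Indeed, among $2m+1$ execution intervals with a common point, one is neither among the $m$ with the earliest release times nor among the $m$ with the latest deadlines.
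Each of its points lies in $m$ of the others, so it could be removed.
We conclude that $n_{J''} \leq 2\min\{m, n_{J'}\}$, and therefore
\[
  \int \eta \one_G \min\{m, n_{J'}\}
  \geq \frac{\eta}{2} \sum_{j \in J''} |E_j \cap G|
  \geq \frac{\eta^2}{2} \sum_{j \in J''} |E_j \cap A|
  \geq \frac{\eta^2}{2} \int_A \min\{m, n_{J'}\}
  \geq \frac{\eta^2}{2}\, v(J').
\]
The schedule now exists by Lemma~\ref{lem:flow}.
\end{proof}

\section{Modification of the LP-Solution for Analysis}\label{sec:analysis}
This section proves the following convexity theorem and derives the approximation guarantee from it.
The algorithm never executes the construction, since it finds a set which is almost as good by enumeration.

\begin{theorem}\label{thm:convex}
Let $I$ be a block and $\mu_0$ a probability distribution on a finite set $\Omega$.
For every $\omega \in \Omega$, let $A_\omega \subseteq I$ be an on-set which serves a vector $v^\omega$ with $v^\omega_j = p_j$ for all inner jobs $j$ of $I$.
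Then some time set $A \subseteq I$ serves $\sum_\omega \mu_0(\omega) v^\omega$ and has
\[
  \costs(A) \leq (1+45\eta) \sum_{\omega \in \Omega} \mu_0(\omega) \costs(A_\omega) + \kappa C .
\]
\end{theorem}

We fix these data, assume $\mu_0(\omega) > 0$ for all $\omega$, and call the elements of $\Omega$ \emph{patterns}.

\subsection{Augmentation and Mixtures}
For every pattern $\omega$, let $G_\omega$ be the on-set given by Lemma~\ref{lem:reserve} for $A_\omega$ and $v^\omega$.
Let $F_\omega$ consist of the first slot of each component of $A_\omega$.
We define the \emph{augmented profile} and the \emph{cost density} of $\omega$ as
\[
  y_\omega \coloneqq \one_{A_\omega} + \eta \one_{G_\omega} \leq 1
  \qquad\text{and}\qquad
  \rho_\omega \coloneqq y_\omega + q \one_{F_\omega} .
\]
Then $\rho_\omega(I) \leq (1+2\eta)\costs(A_\omega)$.
For an interval $Y$, all but at most two of the components of $A_\omega$ which overlap $Y$ have their first slot inside $Y$.
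Rounding $A_\omega \cap Y$ to slots adds a length of at most $2$.
Hence
\begin{equation}\label{eq:restrict}
  \costs(A_\omega \cap Y) - |A_\omega \cap Y| \leq q\, |F_\omega \cap Y| + 2\kappa .
\end{equation}

The functions $y_\omega$ and $\rho_\omega$ stay fixed from now on.
What changes is the distribution used in each part of $I$, together with the schedules of the boundary jobs of that part.

\begin{definition}\label{def:mixture}
A \emph{mixture} $M$ consists of a closed interval $X \subseteq I$, a distribution $\mu$ on $\Omega$ with positive entries, and a schedule $x^\omega$ in $y_\omega \one_X$ for every $\omega$, such that the following invariants hold for every inner job $j$ of $X$ and every $\omega$.
\begin{enumerate}
\item $\int_{A_\omega} x^\omega_j \geq p_j$.
\item $\int x^\omega_j \geq (1 + \eta^2/2)\, p_j$ if $j$ is loose for $A_\omega$.
\end{enumerate}
The \emph{demand} of $M$ is given by $\dem_j(M) \coloneqq p_j$ for inner jobs of $X$ and $\dem_j(M) \coloneqq \sum_\omega \mu(\omega) \int x^\omega_j$ for all other jobs.
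Its \emph{weight} $W(M)$ and its \emph{potential} $\Phi(M)$ are
\[
  W(X,\mu) \coloneqq \sum_\omega \mu(\omega)\, \rho_\omega(X)
  \qquad\text{and}\qquad
  \Phi(X,\mu) \coloneqq \sum_\omega \mu(\omega) \bigl(1-\mu(\omega)\bigr) \rho_\omega(X).
\]
\end{definition}

For fixed $\mu$, both $W$ and $\Phi$ are additive in $X$, and $0 \leq \Phi \leq W$.
A mixture of weight $0$ has demand $0$, and we discard such mixtures.
Adding the schedule of Lemma~\ref{lem:reserve} to a schedule in $A_\omega$ for $v^\omega$, for every $\omega$, yields an \emph{initial mixture} $M_0$ on $I$ with distribution $\mu_0$.
It satisfies
\begin{equation}\label{eq:initial}
  \dem(M_0) \geq \sum_\omega \mu_0(\omega) v^\omega
  \qquad\text{and}\qquad
  W(M_0) \leq (1+2\eta) \sum_\omega \mu_0(\omega) \costs(A_\omega).
\end{equation}

\subsection{Cutting a Mixture}
In this subsection and the next, we fix a mixture $M = (X, \mu, (x^\omega))$ of weight $W > 0$ and write
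\[
  y \coloneqq \sum_\omega \mu(\omega) y_\omega, \qquad
  \rho \coloneqq \sum_\omega \mu(\omega) \rho_\omega, \qquad
  \bar x \coloneqq \sum_\omega \mu(\omega) x^\omega, \qquad
  \slack(Q) \coloneqq |Q| - y(Q), \qquad
  h \coloneqq \frac{2W}{k} .
\]
Only loose jobs have a reserve, so we must be careful where we cut.
A point $t \in X$ is \emph{good} if every interval $Y \subseteq X$ containing $t$ has $\slack(Y) \geq 2\eta|Y|$.
Otherwise it is \emph{bad}.
Stretches without good points have little slack, so it is cheap to keep the system on throughout them.

\begin{lemma}\label{lem:cut}
We can cut $X$ at good points into at most $2B+1$ intervals, each declared either \emph{saturated} or a \emph{child}, such that the following holds.
\begin{enumerate}
\item Every child $Y$ has $\rho(Y) \leq W/B$.
\item The union $Z$ of the saturated intervals has $|Z| \leq (1+8\eta)\rho(Z) + 8W/k$.
\item If there is a child, then the first and the last interval are saturated and have slack at least $h$ each.
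We call them the \emph{left} and the \emph{right buffer}.
\end{enumerate}
\end{lemma}
\begin{proof}
Every bad point lies in an interval $Y' \subseteq X$ with $\slack(Y') < 2\eta|Y'|$.
After a slight enlargement, $Y'$ is open relative to $X$.
We call such an interval a \emph{witness}.
All its points are bad, so the good points form a closed set.

Let $Y$ be an interval each of whose endpoints is good or an endpoint of $X$.
We claim that the set of bad points in $Y$ has slack at most $4\eta|Y|$.
The witnesses of these points contain no good point and thus lie in $Y$.
Any compact set of bad points in $Y$ is covered by finitely many of them, and an inclusion-minimal such cover contains no point more than twice.
The compact set therefore has slack at most $2\eta \cdot 2|Y|$.
Taking the supremum over compact sets proves the claim.

Let $S$ be the closed set of good points $t$ for which both $[\min X, t]$ and $[t, \max X]$ have slack at least $h$.
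All other good points lie in one prefix and one suffix of slack at most $h$ each.
If $S$ has fewer than two points, we declare all of $X$ saturated, and the claim gives $\slack(X) \leq 4\eta|X| + 2h$.

Otherwise we cut at $\min S$ and $\max S$ and declare the two outer intervals saturated.
Each such buffer $Y$ has $h \leq \slack(Y) \leq 4\eta|Y| + h$.
Choose $B-1$ division points which split $[\min S, \max S]$ into $B$ parts with equal integrals of $\rho$.
For each division point, cut at the last good point not after it and at the first good point not before it.
This yields at most $2B-1$ intervals between the buffers.
Those with $\rho(Y) \leq W/B$ are the children, and the others are saturated.
Each of the latter has a division point in its interior, and hence no good point in its interior.
By the claim, its slack is at most $4\eta$ times its length.

In both cases $|Z| - y(Z) \leq 4\eta|Z| + 2h$.
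Since $y \leq \rho$ and $1/(1-4\eta) \leq 1+8\eta \leq 2$, the second property follows.
\end{proof}

We fix one such partition for every mixture.
A family of mixtures $M_Y$, one on each child $Y$, \emph{covers} $M$ if there is a schedule $z$ in $Z$ with
\[
  \int z_j + \sum_Y \dem_j(M_Y) \geq \dem_j(M) \qquad\text{for all } j \in J .
\]
In this case, if time sets $A_Y \subseteq Y$ serve the demands of the $M_Y$, then $Z \cup \bigcup_Y A_Y$ serves the demand of $M$.
The \emph{restrictions} $M|_Y \coloneqq (Y, \mu, (x^\omega \one_Y))$ cover $M$ with $z = \bar x \one_Z$.
Indeed, an inner job of a child has demand $p_j$ on both sides, and for every other job the left-hand side equals $\int \bar x_j \geq \dem_j(M)$.

We next measure how far a child is from using a single pattern.
A pattern of tiny probability can be very expensive on a child, and we leave such patterns out of this measure.

\begin{definition}
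A pattern $\omega$ is \emph{light} for a child $Y$ if $\rho_\omega(Y) \leq \rho(Y)/\eta$.
Let $\Omega_Y$ be the set of light patterns and $L_Y \coloneqq \mu(\Omega_Y)$.
The \emph{variances} of $Y$ and of $M$ are
\[
  V_Y \coloneqq \sum_{\omega \in \Omega_Y} \mu(\omega) \bigl(L_Y - \mu(\omega)\bigr) \rho_\omega(Y)
  \qquad\text{and}\qquad
  V(M) \coloneqq \sum_Y V_Y .
\]
\end{definition}
Markov's inequality gives $L_Y \geq 1-\eta$.
A child of small variance can be rounded directly.

\begin{lemma}\label{lem:finish}
For every child $Y$, the demand of $M|_Y$ is served by a time set $A_Y \subseteq Y$ with
\[
  \costs(A_Y) \leq (1+10\eta)\rho(Y) + 8V_Y + (k+4)\kappa .
\]
\end{lemma}
\begin{proof}
Choose a light pattern $\omega$ which minimizes $e \coloneqq (1-\mu(\omega))\rho_\omega(Y)$.
We average this expression over the light patterns $\xi$ with weights $\mu(\xi)/L_Y$ and use $1 - \mu(\xi) \leq L_Y - \mu(\xi) + \eta$ to obtain
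\[
  e \leq \bigl(V_Y + \eta\rho(Y)\bigr)/L_Y \leq 2V_Y + 2\eta\rho(Y).
\]
Apply Lemma~\ref{lem:compact} on $Y$ to the vector $\dem(M|_Y)$ with $r = k$ and
\[
  A_0 = A_\omega \cap Y, \qquad \alpha = \mu(\omega), \qquad y_1 = y\one_Y - \alpha\one_{A_0}, \qquad x^0 = x^\omega \one_{A_0}, \qquad x^1 = \bar x \one_Y - \alpha x^0 .
\]
Its assumptions on the inner jobs hold by Invariant~1.
Since $k \geq 1/\eta$, the resulting set has $|A_Y| \leq y(Y) + 2\eta\rho(Y) + 3e$.
By~\eqref{eq:costs} and~\eqref{eq:restrict},
\[
  \costs(A_Y) \leq \costs(A_0) - |A_0| + |A_Y| + (k+2)\kappa \leq q|F_\omega \cap Y| + |A_Y| + (k+4)\kappa .
\]
Moreover, $q|F_\omega \cap Y| \leq \alpha q |F_\omega \cap Y| + e$ and $\alpha q|F_\omega \cap Y| + y(Y) \leq \rho(Y)$.
Together these give $\costs(A_Y) \leq (1+2\eta)\rho(Y) + 4e + (k+4)\kappa$, and the bound on $e$ completes the proof.
\end{proof}

\subsection{Reweighting a Mixture}
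If the variance is large, we can instead decrease the potential.
This is the main step of the analysis.

\begin{lemma}\label{lem:reweight}
There are mixtures $M_Y$ on the children which cover $M$ and satisfy
\[
  \sum_Y W(M_Y) = W - \rho(Z)
  \qquad\text{and}\qquad
  \sum_Y \Phi(M_Y) \leq \Phi(M) - \delta^2 V(M) + W/D .
\]
\end{lemma}
\begin{proof}
If there is no child, the schedule $z = \bar x$ proves the claim.
Otherwise, let $U$ be the union of the children.
We first define $2k^2$ statistics of the room available to the boundary jobs of $X$.
We then choose new distributions which preserve these statistics, and finally we check the boundary jobs and the inner jobs.

\emph{Statistics.}
Let $\Pi \coloneqq \{(\omega,t) \in \Omega \times U \mid y_\omega(t) > 0\}$, equipped with the measure $\lambda$ of density $\mu(\omega) y_\omega(t)$ with respect to $t$.
Its total measure is $y(U) \leq W$.
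The \emph{left load} of a pair in $\Pi$ is
\[
  \ell(\omega,t) \coloneqq \frac{1}{y_\omega(t)} \sum_{j \text{ left job of } X} x^\omega_j(t) \ \in [0,m].
\]
Cut $\Pi$ into $k$ \emph{strips} of equal measure which are consecutive in time.
Independently, order $\Pi$ by decreasing left load, breaking ties by $\omega$ and then by $t$, and cut it into $k$ consecutive \emph{bands} of equal measure.
Every strip and every band has measure at most $W/k = h/2$.
The $k^2$ intersections of a strip with a band are the \emph{left cells}.
The right jobs define a right load and $k^2$ \emph{right cells} in the same way.
Every cell is a finite union of sets of the form $\{\omega\} \times (\text{interval})$.

\emph{New distributions.}
For a child $Y$ and a light pattern $\xi \in \Omega_Y$, define the distribution
\[
  \mu_Y^\xi(\omega) \coloneqq
  \begin{cases}
    (1-\delta)\mu(\omega) + \delta L_Y & \text{if } \omega = \xi,\\
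    (1-\delta)\mu(\omega) & \text{if } \omega \in \Omega_Y \setminus \{\xi\},\\
    \mu(\omega) & \text{if } \omega \notin \Omega_Y .
  \end{cases}
\]
Since $\xi$ is light and $\delta \leq \eta$, we have
\begin{equation}\label{eq:small}
  \mu_Y^\xi \geq (1-\delta)\mu
  \qquad\text{and}\qquad
  W(Y, \mu_Y^\xi) \leq (1+\delta/\eta)\rho(Y) \leq 2W/B .
\end{equation}
If $\xi$ is drawn from $\Omega_Y$ with probability $\mu(\xi)/L_Y$, then $\mu_Y^\xi(\omega)$ has mean $\mu(\omega)$.
Its variance is $\delta^2 \mu(\omega)(L_Y - \mu(\omega))$ for light $\omega$ and $0$ otherwise.
The mean of $\Phi(Y,\mu_Y^\xi)$ is therefore $\Phi(Y,\mu) - \delta^2 V_Y$.

Consider variables $\nu_{Y,\xi} \geq 0$ with $\sum_{\xi \in \Omega_Y} \nu_{Y,\xi} = 1$ for every child $Y$.
They define distributions $\mu_Y \coloneqq \sum_\xi \nu_{Y,\xi}\, \mu_Y^\xi$ and a measure $\lambda'$ on $\Pi$ with density $\mu_Y(\omega) y_\omega(t)$ for $t \in Y$.
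We impose $2k^2+2$ further linear equations:
\begin{align*}
  \lambda'(Q) &= \lambda(Q) \qquad \text{for every left or right cell } Q,\\
  \textstyle\sum_Y W(Y,\mu_Y) &= W - \rho(Z),\\
  \textstyle\sum_{Y,\xi} \nu_{Y,\xi}\, \Phi(Y,\mu_Y^\xi) &= \textstyle\sum_Y \Phi(Y,\mu) - \delta^2 V(M).
\end{align*}
The choice $\nu_{Y,\xi} = \mu(\xi)/L_Y$ gives $\mu_Y = \mu$ and satisfies all of them.
We may thus fix a basic feasible solution.
Its number of positive variables exceeds the number of children by at most $2k^2+2$, and every child has at least one.
So apart from at most $2k^2+2$ exceptions, a child has $\nu_{Y,\xi} = 1$ for a single $\xi$ and contributes exactly $\Phi(Y,\mu_Y)$ to the left-hand side of the last equation.
The bounds~\eqref{eq:small} carry over to the convex combinations $\mu_Y$, so each exceptional child has $\Phi(Y,\mu_Y) \leq 2W/B$.
Since $(2k^2+2) \cdot 2W/B = W/D$, we obtain
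\[
  \sum_Y \Phi(Y,\mu_Y) \leq \Phi(M) - \delta^2 V(M) + W/D .
\]

\emph{Boundary jobs.}
For a left job $j$ of $X$, let $v_j \coloneqq \int_U \bar x_j$.
We reschedule these volumes in two places.
The first is $\Pi$, with the new measure $\lambda'$ and the capacities $\ell(\omega,t)$.
The second is the left buffer, with the measure of density $1-y$ and capacity $m$.
A job is eligible at time $t$ if $t \in E_j$.
Both places split into finitely many elements on which all these data are constant, so the first part of Lemma~\ref{lem:flow} is applicable.

Let $J'$ be a set of left jobs with $v_j > 0$.
Their execution intervals contain the whole left buffer, whose measure is at least $h$.
The buffer therefore contributes at least $h \min\{m, |J'|\}$ to the condition of Lemma~\ref{lem:flow}.
For $u \geq 0$, let
\[
  S_u \coloneqq \{(\omega,t) \in \Pi \mid \ell(\omega,t) > u \text{ and } n_{J'}(t) > u\}.
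\]
This set is empty for $u \geq \min\{m,|J'|\}$.
The first condition in its definition selects some complete bands and part of at most one more.
Since $n_{J'}$ is nonincreasing on $X$, the second selects some complete strips and part of at most one more.
Thus $S_u$ consists of complete left cells and a remainder contained in the union of one band and one strip.
The cells have kept their measure, so $\lambda(S_u) \leq \lambda'(S_u) + h$.
The old schedules give the first inequality in
\[
  v(J') \leq \int_\Pi \min\{\ell, n_{J'}\}\, d\lambda
  = \int_0^{\min\{m,|J'|\}} \lambda(S_u)\, du
  \leq \int_\Pi \min\{\ell, n_{J'}\}\, d\lambda' + h \min\{m, |J'|\}.
\]
Hence Lemma~\ref{lem:flow} provides rates which give every left job at least $v_j$.
On $U$, we replace $x^\omega_j(t)$ for each left job $j$ by $y_\omega(t)$ times its new rate at $(\omega,t)$.
On the buffer, the rates multiplied by $1-y$ form a schedule $z^{\mathrm{left}}$ in $1-y$.
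We treat the right jobs symmetrically, using the right load, the right cells and the right buffer, and obtain a schedule $z^{\mathrm{right}}$.

Let $\tilde x^\omega$ be the result of both replacements.
Neither load has increased at any pair, and the inner jobs of $X$ are untouched.
So $\tilde x^\omega$ is a schedule in $y_\omega$, both invariants persist, and $M_Y \coloneqq (Y, \mu_Y, (\tilde x^\omega \one_Y))$ is a mixture.
The two buffers are different saturated intervals, so $z \coloneqq \bar x \one_Z + z^{\mathrm{left}} + z^{\mathrm{right}}$ is a schedule in $Z$.
A boundary job $j$ of $X$ is not an inner job of any child, and we have just shown that
\[
  \int z_j + \sum_Y \dem_j(M_Y) \geq \int_Z \bar x_j + \int_U \bar x_j = \dem_j(M).
\]

\emph{Inner jobs.}
Let $j$ be an inner job of $X$.
If it is an inner job of a child, its demand there is $p_j$.
If it is an inner job of a saturated interval, then $\int z_j \geq p_j$ by Invariant~1.
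Otherwise $E_j$ contains one of the cut points.
This point is good, so
\[
  \sum_\omega \mu(\omega) \frac{|E_j \setminus A_\omega|}{|E_j|} \geq \frac{\slack(E_j)}{|E_j|} \geq 2\eta .
\]
The patterns for which $j$ is not loose contribute at most $\eta$ to this sum.
Those for which it is loose therefore have probability at least $\eta$.
With both invariants and $\mu_Y \geq (1-\delta)\mu$, we conclude that
\[
  \int z_j + \sum_Y \dem_j(M_Y) \geq (1-\delta) \int \bar x_j \geq \Bigl(1 - \frac{\eta^3}{4}\Bigr)\Bigl(1 + \frac{\eta^3}{2}\Bigr) p_j \geq p_j .
\]
Hence the mixtures $M_Y$ cover $M$.
\end{proof}

A job draws on its reserve only in the last case of this proof.
It is then an inner job of no child, so repeated applications of the lemma never draw on that reserve again.

\subsection{Approximation Guarantee}
\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Generation $0$ consists of the initial mixture $M_0$.
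Generation $i+1$ arises by applying Lemma~\ref{lem:reweight} to every mixture of generation $i$.
Let $W_i$, $\Phi_i$ and $V_i$ be the total weight, potential and variance of generation $i$.
By the lemma, $W_{i+1} \leq W_i$ and
\[
  \Phi_{i+1} \leq \Phi_i - \delta^2 V_i + W_0/D .
\]
Summing over $0 \leq i < D$ gives $\delta^2 \sum_{i<D} V_i \leq \Phi_0 + W_0 \leq 2W_0$.
Hence some generation $g < D$ has $V_g \leq 2W_0/(\delta^2 D) = 2\eta W_0$.

Let $A$ be the union of the saturated intervals of all mixtures in generations $0, \ldots, g$ and of the sets $A_Y$ which Lemma~\ref{lem:finish} provides for the children of the mixtures in generation $g$.
A mixture of generation $g$ is covered by its restrictions, and every earlier mixture is covered by its successors.
By backward induction, the part of $A$ in the interval of any of these mixtures serves the demand of that mixture.
In particular, $A$ serves $\dem(M_0)$, and by~\eqref{eq:initial} it serves $\sum_\omega \mu_0(\omega) v^\omega$.

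Let $R_i$ be the sum of the values $\rho(Z)$ over generation $i$, so that $W_{i+1} = W_i - R_i$.
By Lemma~\ref{lem:cut}, the saturated intervals of generation $i$ have total length at most $(1+8\eta)R_i + 8W_0/k$.
The values $\rho(Y)$ of the children in generation $g$ sum to $W_g - R_g = W_0 - \sum_{i \leq g} R_i$.
The saturated intervals and children used for $A$ are leaves of a tree of depth at most $D$ in which every node has at most $2B+1$ successors.
There are thus at most $(2B+1)^D$ of them, and each incurs additive costs of at most $(k+4)\kappa$.
With~\eqref{eq:costs} and Lemma~\ref{lem:finish}, we obtain
\[
  \costs(A) \leq (1+10\eta)W_0 + \frac{8DW_0}{k} + 8V_g + \kappa C \leq (1+34\eta)W_0 + \kappa C .
\]
The theorem follows from~\eqref{eq:initial} and $(1+34\eta)(1+2\eta) \leq 1+45\eta$.
\end{proof}

\begin{theorem}\label{thm:approx}
Algorithm~\ref{alg:main} returns an on-set of costs at most $(1+\varepsilon)\OPT$.
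\end{theorem}
\begin{proof}
Let $A^* \subseteq [0,d]$ be an optimal on-set, and fix a schedule in it which gives every job $j$ exactly $p_j$.
If there is only one block $I$, then $v^I = p$, and Lemma~\ref{lem:config} gives $\costs(A_I) \leq (1+3\eta)\OPT$.
So assume that there are $b \geq 2$ blocks.

Cutting $A^*$ at the block boundaries creates fewer than $b$ additional components.
For every block $I$, apply Lemma~\ref{lem:config} to $A^* \cap I$ and the volumes scheduled in it, and give the resulting configuration weight $1$.
This is a solution of~\eqref{eq:lp}.
By Lemma~\ref{lem:blocks}, the optimal value $\LP$ of the program therefore satisfies
\[
  \LP \leq (1+3\eta)(\OPT + bq) \leq (1+3\eta)(1+\eta)\OPT .
\]

Now consider the solution computed by the algorithm and a block $I$.
Every configuration $A$ with $\mu_{I,A} > 0$ serves $v^{I,A}/\mu_{I,A}$, and this vector equals $p_j$ on the inner jobs of $I$.
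The average of these vectors is $v^I$.
Theorem~\ref{thm:convex} and Lemma~\ref{lem:config} show that
\[
  \costs(A_I) \leq (1+3\eta)\Bigl( (1+45\eta) \sum_A \mu_{I,A} \costs(A) + \kappa C \Bigr).
\]
We sum over all blocks and use Lemma~\ref{lem:blocks} once more.
The costs of the output are at most
\[
  (1+3\eta)\bigl((1+45\eta)\LP + \eta\OPT\bigr)
  \leq (1+3\eta)^2 (1+\eta)^2 (1+45\eta) \OPT
  \leq e^{53\eta}\OPT
  \leq (1+\varepsilon)\OPT . \qedhere
\]
\end{proof}

\section{Running Time}\label{sec:time}
The number of configurations depends on the length of the horizon, which can be exponential in the input length.
A preprocessing step removes this dependence.

\begin{theorem}\label{thm:time}
A schedule of costs at most $(1+\varepsilon)\OPT$ can be computed in time $(n/\varepsilon)^{f(\varepsilon)} \cdot \poly(\mathcal{L})$, where $\mathcal{L}$ is the binary length of the input and $f(\varepsilon) = 2^{\mathcal{O}(\varepsilon^{-7}\log(1/\varepsilon))}$.
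\end{theorem}
\begin{proof}
By Lemma~\ref{lem:flow}, the feasibility of an on-set depends only on its number of slots in each elementary interval, and it is monotone in these numbers.
We first solve a small Linear Program with a variable $a_Y \in [0,|Y|]$ for every elementary interval $Y$.
It minimizes $\sum_Y a_Y$ subject to the condition that the profile with value $a_Y/|Y|$ on each $Y$ serves $p$.
Its optimal value $a^*$ is at most $\OPT$.
The first $\lceil a_Y \rceil$ slots of all intervals $Y$ form a feasible on-set of costs at most $a^* + 2n(q+1)$.
Let $H \coloneqq \lceil 2n(q+1)/\varepsilon \rceil$.
If $a^* \geq H$, this on-set is a $(1+\varepsilon)$-approximation and we return it.

Otherwise $\OPT \leq 2H$.
We then shorten every elementary interval of length greater than $5H$ to length $5H$.
An optimal on-set has at most $2H$ slots, so the shortening can be done by deleting slots in which it is off.
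The new instance is thus feasible and its optimum is at most $\OPT$.
Algorithm~\ref{alg:main} finds a feasible on-set for it of costs at most $(1+\varepsilon)\OPT \leq 4H$.
This on-set is off in some slot of every shortened interval.
We reinsert the deleted time at such a slot, which changes neither costs nor feasibility.

In the shortened instance, the blocks cover a length of at most $10nH + q + 2$.
Since $\sigma \geq \eta(q+1)/2$, there are $\mathcal{O}(n^2/\varepsilon^2)$ possible endpoints for components.
Each of the at most $n+1$ blocks therefore has $(n/\varepsilon)^{\mathcal{O}(NK)}$ configurations.
The program~\eqref{eq:lp} has $\mathcal{O}(n^2)$ variables and constraints per configuration, and a rational optimal solution can be found in time polynomial in its size.
Whether a configuration serves $v^I$ is decided by one maximum flow calculation on the jobs and the elementary intervals.
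A last flow calculation yields the schedule itself, as described in the proof of Lemma~\ref{lem:flow}.
Finally, \eqref{eq:constants} gives $D = 16/\eta^7$ and $B = \poly(1/\eta)$, and hence $NK = 24C/\eta^3 = 2^{\mathcal{O}(\varepsilon^{-7}\log(1/\varepsilon))}$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{20}

\bibitem[Albers and van~der Heijden(2026)]{albers}
S.~Albers and G.~W. van~der Heijden.
\newblock Scheduling to maximize weighted throughput with an active-time budget.
\newblock arXiv:2608.29418, 2026.

\bibitem[Antoniadis et~al.(2020)]{agkk}
A.~Antoniadis, N.~Garg, G.~Kumar, and N.~Kumar.
\newblock Parallel machine scheduling to minimize energy consumption.
\newblock In \emph{Proceedings of SODA}, pages 2758--2769, 2020.

\bibitem[Antoniadis et~al.(2021)]{skeletons}
A.~Antoniadis, G.~Kumar, and N.~Kumar.
\newblock Skeletons and minimum energy scheduling.
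\newblock In \emph{Proceedings of ISAAC}, pages 51:1--51:16, 2021.

\bibitem[Baptiste et~al.(2007)]{baptiste}
P.~Baptiste, M.~Chrobak, and C.~D{\"u}rr.
\newblock Polynomial time algorithms for minimum energy scheduling.
\newblock In \emph{Proceedings of ESA}, pages 136--150, 2007.

\bibitem[Bidlingmaier(2023)]{pltr}
G.~Bidlingmaier.
\newblock Greedy minimum-energy scheduling.
\newblock arXiv:2307.00949, 2023.

\bibitem[Bidlingmaier(2026)]{hardness}
G.~Bidlingmaier.
\newblock Minimum-energy scheduling with wake-up costs: Online equivalence and offline complexity.
\newblock arXiv:2612.08972, 2026.

\bibitem[C{\u a}linescu and Wang(2021)]{cw}
G.~C{\u a}linescu and K.~Wang.
\newblock A new LP rounding algorithm for the active time problem.
\newblock \emph{Journal of Scheduling}, 24, 2021.

\bibitem[Cao et~al.(2022)]{nested}
N.~Cao, J.~T. Fineman, S.~Li, J.~Mestre, K.~Russell, and S.~W. Umboh.
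\newblock Nested active-time scheduling.
\newblock In \emph{Proceedings of ISAAC}, 2022. arXiv:2207.12507.

\bibitem[Chang et~al.(2014)]{cgk}
J.~Chang, H.~N. Gabow, and S.~Khuller.
\newblock A model for minimizing active processor time.
\newblock \emph{Algorithmica}, 70, 2014. arXiv:1208.0312.

\bibitem[Chang et~al.(2017)]{ckm}
J.~Chang, S.~Khuller, and K.~Mukherjee.
\newblock LP rounding and combinatorial algorithms for minimizing active and busy time.
\newblock \emph{Journal of Scheduling}, 20, 2017. Conference version in SPAA 2014.

\bibitem[Chuzhoy et~al.(2006)]{cor}
J.~Chuzhoy, R.~Ostrovsky, and Y.~Rabani.
\newblock Approximation algorithms for the job interval selection problem and related scheduling problems.
\newblock \emph{Mathematics of Operations Research}, 31, 2006.

\bibitem[Eldan(2013)]{eldan}
R.~Eldan.
\newblock Thin shell implies spectral gap up to polylog via a stochastic localization scheme.
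\newblock \emph{Geometric and Functional Analysis}, 23, 2013.

\bibitem[Horn(1974)]{horn}
W.~A. Horn.
\newblock Some simple scheduling algorithms.
\newblock \emph{Naval Research Logistics Quarterly}, 21, 1974.

\bibitem[Irani et~al.(2003)]{irani}
S.~Irani, S.~K. Shukla, and R.~K. Gupta.
\newblock Algorithms for power savings.
\newblock In \emph{Proceedings of SODA}, pages 37--46, 2003.

\bibitem[Kahane(1969)]{kahane}
J.-P. Kahane.
\newblock Trois notes sur les ensembles parfaits lin{\'e}aires.
\newblock \emph{L'Enseignement Math{\'e}matique}, 15, 1969.

\bibitem[Kumar and Khuller(2018)]{kk}
S.~Kumar and S.~Khuller.
\newblock Brief announcement: A greedy 2 approximation for the active time problem.
\newblock In \emph{Proceedings of SPAA}, 2018.

\bibitem[McNaughton(1959)]{mcnaughton}
R.~McNaughton.
\newblock Scheduling with deadlines and loss functions.
\newblock \emph{Management Science}, 6, 1959.

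\bibitem[Moran(1958)]{moran}
P.~A.~P. Moran.
\newblock Random processes in genetics.
\newblock \emph{Mathematical Proceedings of the Cambridge Philosophical Society}, 54, 1958.

\bibitem[Saha and Purohit(2021)]{sp}
S.~Saha and M.~Purohit.
\newblock NP-completeness of the active time scheduling problem.
\newblock arXiv:2112.03255, 2021.

\bibitem[Starr(1969)]{starr}
R.~M. Starr.
\newblock Quasi-equilibria in markets with non-convex preferences.
\newblock \emph{Econometrica}, 37, 1969.

\end{thebibliography}

\section*{Appendix}
\begin{proof}[Proof of Lemma~\ref{lem:flow}]
For the first part, build a network with an edge of capacity $v_j$ from the source to every job $j$, an edge of capacity $\lambda_i$ from $j$ to $i$ whenever $j \in J_i$, and an edge of capacity $\lambda_i \ell_i$ from every element $i$ to the sink.
The rates exist if and only if there is a flow of value $v(J)$.
Consider the cuts whose source side contains exactly the jobs of $J'$.
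Each element can be placed on its cheaper side independently, so the smallest such cut has capacity
\[
  v(J \setminus J') + \sum_i \lambda_i \min\{\ell_i, |J_i \cap J'|\}.
\]
The max-flow min-cut theorem gives the claim.

For the second part, take as elements the intervals $Y$ of a partition on which $y$ and all $\one_{E_j}$ are constant, with measure $y(Y)$ and capacity $m$.
Rates multiplied by $y$ form a schedule.
Conversely, averaging a schedule over each $Y$ yields rates.

For the third part, a feasible on-set clearly serves $p$.
Let $A$ be an on-set which serves $p$, and take as elements the elementary intervals $Y$, with measure $|A \cap Y|$ and capacity $m$.
The network has integer capacities and hence an integer flow of value $p(J)$.
Within each $Y$ we use the wrap-around rule of \citet{mcnaughton}: we write the job volumes one after another into $m$ rows, each consisting of the slots of $A \cap Y$.
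No job has more than $|A \cap Y|$ units in $Y$, so none receives a slot twice.
Listing the start and end of every job in every row describes this schedule in polynomial space.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
Each of the first $s$ segments contains an execution interval and hence a slot of an optimal on-set.
This gives $\OPT \geq s$.
Pick such a slot in the first, third, fifth, and every further odd-numbered one of these segments.
There is a wake-up no later than the start of the first picked slot.
Between two consecutive picked slots, either there is another wake-up, or the system is on throughout the segment between them, whose length exceeds $q$.
These charges are disjoint, so $\OPT \geq qs/2$.
The two bounds together give $s\kappa \leq 4\OPT$.

We have $b = \lceil (s+1)/N \rceil \leq s/N + 1$.
If $b \geq 2$, then $s \geq N$ and therefore $b \leq 2s/N$.
It follows that $b\kappa C \leq 8C\OPT/N = \eta\OPT$.
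\end{proof}

\end{document}
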